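\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title[Examples of non-round convex shrinkers]{Examples of non-round convex shrinkers for flows by powers of the mean curvature and of $\sigma_k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1\le k\le n-1$ and $\alpha\ge 1/k$, the round sphere is the only closed strictly convex shrinker of the flow by $\sigma_k^\alpha$ in $\R^{n+1}$. We show that the bound $1/k$ is sharp, by constructing $n-k$ further shrinkers for every $\alpha<1/k$ at which the sphere is linearly stable. We also prove that convergence to a round point fails for every $\alpha<1/k$, and fails on an open set of initial data when $1/(k+2)<\alpha<1/k$. In particular, Huisken's theorem does not extend to any power $\alpha<1$ of the mean curvature.
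\end{abstract}

\maketitle

\section{Introduction}

A family of convex hypersurfaces $M_t\subset\R^{n+1}$ moves by the $\sigma_k^\alpha$-flow if
\begin{equation}\label{flow}
\partial_tX=-\sigma_k^\alpha\,\nu,
\end{equation}
where $\nu$ is the outer unit normal, $\sigma_k$ is the $k$-th elementary symmetric function of the principal curvatures, and $\alpha>0$. The case $k=1$ is the flow by powers of the mean curvature, and $k=n$ is the flow by powers of the Gauss curvature. A hypersurface is a \emph{shrinker} if
\begin{equation}\label{shr}
\sigma_k^\alpha=\langle X,\nu\rangle ,
\end{equation}
so that it evolves under \eqref{flow} by homotheties. Strict convexity will mean that all principal curvatures are positive.

We begin with examples. The explicit shrinkers include
\begin{itemize}
\item the sphere of radius $\binom nk^{\alpha/(1+k\alpha)}$ about the origin,
\item the cylinders $\R^{n-m}\times S^m$ of radius $\binom mk^{\alpha/(1+k\alpha)}$, for $k\le m\le n-1$,
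\item ellipsoids of a suitable volume, when $k=n$ and $\alpha=1/(n+2)$.
\end{itemize}
Modulo translations and scaling, the sphere is strictly linearly stable exactly when $k\alpha>n/(n+2)$. For small powers, other closed shrinkers were found by Andrews \cite{A1} for curves and by Anada \cite{An} for the harmonic mean curvature flow of surfaces. Recent constructions for the Gauss curvature with $\alpha<1/(n+2)$ are in \cite{AR,Bif}.

We turn to rigidity. Huisken \cite{H} proved that mean curvature flow contracts convex hypersurfaces to round points. For $k=n$, the same holds for all $\alpha>1/(n+2)$, and the sphere is the only closed strictly convex shrinker. This is due to Andrews \cite{A1} for curves, and to Andrews, Guan and Ni \cite{AGN} together with Brendle, Choi and Daskalopoulos \cite{BCD} in general. Thus, for the Gauss curvature, rigidity holds throughout the range in which the sphere is stable.

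For $k<n$ and $\alpha\ge1/k$, Gao, Li and Ma \cite{GLM} proved that every closed strictly convex shrinker is a sphere. Convergence to a round point was obtained by Andrews \cite{A2} for $\alpha=1/k$. For larger powers, see Schulze \cite{S2} for pinched hypersurfaces, Li, Wang and Wu \cite{LWW} for axially symmetric ones, and Luo, Wei, Zhang and Zhou \cite{LWZZ} for $\alpha=1$.

For $k<n$ and $\alpha<1/k$ much less is known. Strictly convex hypersurfaces still contract to points, by Schulze \cite{S1} for $k=1$ and by Andrews, McCoy and Zheng \cite{AMZ} in general. To our knowledge, the following problem has remained open: do the uniqueness of the sphere and the convergence to round points persist below $\alpha=1/k$? The case $k=n$ suggests that both should hold as long as $k\alpha>n/(n+2)$.

We show that both fail. Our starting point is the method by which Cheng, Lai and Wei \cite{CLW} constructed non-round convex $\lambda$-hypersurfaces.

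\begin{theorem}\label{thm1}
Let $1\le k\le n-1$ and $\frac{n}{n+2}<k\alpha<1$. For each $j\in\{1,\dots,n-k\}$ there is a smooth closed strictly convex shrinker $\Sigma_j\subset\R^{n+1}$ which is invariant under $O(j)\times O(n+1-j)$ and is not a round sphere. No two of the $\Sigma_j$ are similar.
\end{theorem}

\begin{theorem}\label{thm2}
Let $1\le k\le m\le n-1$ and $0<\alpha<1/k$. Put
\[
E_L=\{(x,y)\in\R^{n-m}\times\R^{m+1}:\ L^{-2}|x|^2+|y|^2\le1\}.
\]
For all sufficiently large $L$ the following hold.
\begin{enumerate}
\item[(i)] Let $M_t$, $0\le t<T$, be the maximal solution of \eqref{flow} with $M_0=\partial E_L$. After rigid motions, the hypersurfaces $(T-t)^{-1/(1+k\alpha)}M_t$ converge, locally in the Hausdorff sense, to a round cylinder $\R^{n-m}\times S^m$. The ratio of the diameter of $M_t$ to its inradius is at least $c(T-t)^{-\gamma_0}$ for some $c,\gamma_0>0$.
\item[(ii)] If $k\alpha>\frac{m}{m+2}$, the same is true for every smooth closed strictly convex $M_0$ in a Hausdorff neighborhood of $\partial E_L$. No symmetry is assumed.
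\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm1} shows that the range $\alpha\ge1/k$ in \cite{GLM} is optimal for all $1\le k\le n-1$. Taking $m=k$ in Theorem \ref{thm2} gives an open set of non-round singularities for $1/(k+2)<\alpha<1/k$. For the flow by $H^\alpha$ in any dimension $n\ge2$, this is the interval $1/3<\alpha<1$, on which all convex curves become round.
\end{remark}

\begin{remark}
The idea taken from \cite{CLW}, which builds on \cite{DK}, is to shoot a profile curve from an axis, to show that it misses the closing condition in opposite ways in two extreme regimes, and to conclude by continuity. There the regimes are the plane and the sphere. Here they are very long curves and the sphere, and we read off the sign by comparison with ellipsoids. For $j=k=\alpha=1$, our curves are the caps used as barriers in \cite{ADS}. The proof of Theorem \ref{thm2} follows the improvement of flatness scheme, in the form given by Savin \cite{Sa} and Wang \cite{W}.
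\end{remark}

\section{Preliminaries}

Throughout the paper
\[
1\le k\le m\le n-1,\qquad j=n-m,\qquad \beta=k\alpha\in(0,1),\qquad q=1/\beta .
\]
In the statements about profile curves (Lemmas \ref{exit}--\ref{open} and Propositions \ref{long}, \ref{near}) we also assume $\beta>n/(n+2)$, that is,
\begin{equation}\label{range}
0<q-1<2/n .
\end{equation}
Let $F=\big(\sigma_k/\binom nk\big)^{1/k}$ and $h=\langle X,\nu\rangle$. After a dilation, \eqref{shr} becomes
\begin{equation}\label{Feq}
F=h^q .
\end{equation}

An $O(j)\times O(m+1)$-invariant hypersurface of $\R^j\times\R^{m+1}$ is described by a curve in the quadrant of the variables $(u,v)=(|x|,|y|)$. We parametrize a strictly convex curve by the angle $\theta$ of its outer normal $(\cos\theta,\sin\theta)$. If $r_1$ is its radius of curvature, then
\begin{equation}\label{uv}
\frac{du}{d\theta}=-r_1\sin\theta,\qquad \frac{dv}{d\theta}=r_1\cos\theta,\qquad h=u\cos\theta+v\sin\theta .
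\end{equation}
Put $r_2=v/\sin\theta$ and $r_3=u/\cos\theta$. The principal curvatures are $\kappa_i=1/r_i$, $i=1,2,3$, with multiplicities $1$, $m$ and $j-1$. We write $F(\kappa_1,\kappa_2,\kappa_3)$ with these multiplicities understood, and we use $r_3$ even when $j=1$. Let $\hat\kappa$ be the list of the $n-1$ principal curvatures other than $\kappa_1$. Since $\sigma_k=\kappa_1\sigma_{k-1}(\hat\kappa)+\sigma_k(\hat\kappa)$, equation \eqref{Feq} reads
\begin{equation}\label{r1}
r_1=\frac{\sigma_{k-1}(\hat\kappa)}{\binom nk h^{kq}-\sigma_k(\hat\kappa)} .
\end{equation}
Let $z=\sin^2\theta$, and let a prime denote $d/dz$. Then
\begin{equation}\label{sys}
2z\,r_2'=r_1-r_2,\qquad 2(1-z)\,r_3'=r_3-r_1,\qquad h=zr_2+(1-z)r_3 .
\end{equation}
We consider \eqref{r1}--\eqref{sys} on the domain where $r_2$, $r_3$ and the denominator in \eqref{r1} are positive.

For $a\ge1$ there is a unique $\rho=\rho(a)>0$ with $F(1/\rho,1/\rho,1/a)=a^q$. Since $F$ is at most the largest curvature,
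\begin{equation}\label{rho}
\rho\le a^{-q}.
\end{equation}
Write \eqref{sys} as $z(r_2,r_3)'=f(z,r_2,r_3)$. Then $f(0,\rho,a)=0$. At this point the Jacobian of $f$ in $(r_2,r_3)$ has eigenvalues $0$ and $\frac12(\partial r_1/\partial r_2-1)$. The latter is negative, because $F$ increases in each argument and $h=r_3$ at $z=0$. No eigenvalue is a positive integer, so the Briot--Bouquet theorem gives a unique analytic solution $\Gamma_a$ with $(r_2,r_3)(0)=(\rho,a)$, depending analytically on $(z,a)$.

The curve $\Gamma_a$ starts at $(u,v)=(a,0)$. Near this point $u$ is an analytic function of $v^2=zr_2^2$, so the hypersurface is smooth there. The solution $\Gamma_1$ is the unit sphere, with $r_1=r_2=r_3=1$. We seek $a>1$ for which $\Gamma_a$ reaches $u=0$ exactly at $\theta=\pi/2$.

Define
\[
\xi=hr_3,\qquad \eta=hr_2,\qquad D=hr_1-r_2r_3 .
\]
From \eqref{sys} we get $2h'=r_2-r_3$, and hence
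\begin{equation}\label{xieta}
2z\,\eta'=D,\qquad 2(1-z)\,\xi'=-D,\qquad 2hh'=\eta-\xi .
\end{equation}
On the ellipsoid $u^2/\xi+v^2/\eta=1$ the quantities $\xi,\eta$ are constant, $D=0$, and the curvatures are $(h^3/(\xi\eta),\,h/\eta,\,h/\xi)$. The failure of that ellipsoid to satisfy \eqref{Feq} is measured by
\[
\Psi(h,\xi,\eta)=\log F\Big(\frac{h^3}{\xi\eta},\frac h\eta,\frac h\xi\Big)-q\log h
=(1-q)\log h+\log F\Big(\frac{h^2}{\xi\eta},\frac 1\eta,\frac 1\xi\Big).
\]
Let $\omega(h,\xi,\eta)$ be the value, at the curvatures of the ellipsoid, of
\[
\frac{\partial\log F}{\partial\log\kappa_1}=\frac1k\,\frac{\kappa_1\sigma_{k-1}(\hat\kappa)}{\kappa_1\sigma_{k-1}(\hat\kappa)+\sigma_k(\hat\kappa)} .
\]
This expression is homogeneous of degree zero, and $\sigma_k(\hat\kappa)>0$ because $k\le n-1$. Therefore
\begin{equation}\label{omega}
h\,\partial_h\Psi=2\omega+1-q,\qquad \partial_h\omega>0,\qquad \partial_\eta\Psi<0 .
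\end{equation}

Let $\psi(z)$ be the value of $\Psi$ along $\Gamma_a$. By \eqref{Feq},
\[
\psi=\log F\Big(\kappa_1+\frac{D}{r_1r_2r_3},\kappa_2,\kappa_3\Big)-\log F(\kappa_1,\kappa_2,\kappa_3),
\]
so $\psi$ equals $D$ times a positive analytic function. By \eqref{xieta} and \eqref{omega},
\begin{equation}\label{psi}
\psi'=(2\omega+1-q)\frac{h'}h+\frac{P(z)}{z}\,\psi,
\end{equation}
where $P$ is analytic on the interval of existence, including $z=0$, and $P(0)<0$.

For $a>1$, let $z_a$ be the supremum of all $\bar z\le1$ such that $\Gamma_a$ exists on $[0,\bar z)$ and $\psi<0$ on $(0,\bar z)$.

\begin{lemma}\label{exit}
Let $a>1$.
\begin{enumerate}
\item[(i)] We have $\psi(0)=0$ and $\psi'(0)<0$, so $z_a>0$. On $(0,z_a)$, $\eta$ decreases, $\xi$ increases, $h'<0$, and $v\le r_2<h<a$.
\item[(ii)] If $z_a<1$, then $\Gamma_a$ continues past $z_a$, and at $z_a$ we have $\psi=0$, $\psi'>0$ and $2\omega<q-1$.
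\end{enumerate}
\end{lemma}

\begin{proof}
(i) At $z=0$ we have $D=0$, $h'=(\rho-a)/2<0$, and $\kappa_1=\kappa_2>\kappa_3$. The $n$ logarithmic derivatives of $F$ with respect to the principal curvatures add up to $1$. They are ordered as the curvatures are, since
\[
\lambda_1\partial_1\sigma_k-\lambda_i\partial_i\sigma_k=(\lambda_1-\lambda_i)\,\sigma_{k-1}(\lambda\,|\,1,i),
\]
where $(\lambda\,|\,1,i)$ is the list $\lambda$ without $\lambda_1$ and $\lambda_i$. Hence $\omega\ge1/n$ at $z=0$. By \eqref{range} and \eqref{psi},
\[
(1-P(0))\,\psi'(0)=(2\omega+1-q)\,h'(0)/a<0 .
\]
On $(0,z_a)$ we have $D<0$. By \eqref{xieta}, $\eta$ decreases and $\xi$ increases, so $\xi-\eta\ge a(a-\rho)>0$. Thus $h'<0$ and $r_2<h<r_3$. Finally $v=\sqrt z\,r_2\le r_2$.

(ii) On $[z_a/2,z_a)$, since $v$ increases,
\[
0<v(z_a/2)\le r_2<r_3\le \frac a{1-z_a},\qquad r_1<\frac{r_2r_3}h<r_3 .
\]
The denominator in \eqref{r1} equals $\sigma_{k-1}(\hat\kappa)/r_1$, so it is bounded away from zero. The solution therefore stays in a compact part of its domain and continues past $z_a$. It follows that $\psi(z_a)=0$ and $\psi'(z_a)\ge0$.

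Suppose that $\psi'(z_a)=0$. At $z_a$ we have $h'<0$, so \eqref{psi} gives $2\omega+1-q=0$. We also have $\xi'=\eta'=0$ there. Differentiating \eqref{psi},
\[
\psi''(z_a)=2\,\partial_h\omega\,(h')^2/h>0 .
\]
Then $\psi>0$ just before $z_a$, a contradiction. So $\psi'(z_a)>0$, and \eqref{psi} gives $2\omega<q-1$.
\end{proof}

\begin{lemma}\label{end}
Suppose that $z_a=1$. As $\theta\to\pi/2$, the point $(u,v)$ has a limit $(u_*,v_*)$ with $u_*\ge0$ and $v_*>0$. Both $h$ and $r_2$ tend to $v_*$, and $\kappa_1$ has a finite positive limit. If $u_*=0$, then $\Gamma_a$ generates a smooth closed strictly convex solution of \eqref{Feq}.
\end{lemma}

\begin{proof}
The functions $u$ and $v$ are monotone and lie in $[0,a]$. This gives the limits of $u,v,h$ and $r_2$. Since $\xi$ increases, $\kappa_3=h/\xi$ has a limit $\kappa_3^*\in[0,\infty)$. Because $m\ge k$, we have
\begin{equation}\label{lower}
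\sigma_k(\hat\kappa)\ge\tbinom mk\kappa_2^k,\qquad \sigma_{k-1}(\hat\kappa)\ge\tbinom m{k-1}\kappa_2^{k-1}.
\end{equation}
By \eqref{r1}, $\kappa_1$ then has a finite limit $\kappa_1^*\ge0$. The inequality $D<0$ says that $\kappa_1>h\kappa_2\kappa_3$, so $\kappa_1^*\ge\kappa_3^*$.

Suppose that $\kappa_1^*=0$. Then $\kappa_3^*=0$, and $\binom nkv_*^{kq}=\binom mkv_*^{-k}$. Put $\phi=\pi/2-\theta$. By \eqref{uv}, $v_*-v\le a\cot\theta$. Hence $h=v_*+O(\phi)$ and $\kappa_2=1/v_*+O(\phi)$. Now \eqref{r1} and \eqref{lower} give $\kappa_1\le C\phi$. So $\int r_1\sin\theta\,d\theta$ diverges at $\pi/2$, which contradicts $u\ge0$. Thus $\kappa_1^*>0$.

If $u_*=0$, the curve is a graph $v=U(u)$ near $u=0$, where $U$ is $C^2$ up to $u=0$, $U'(0)=0$ and $U''(0)=-\kappa_1^*$. Then $|y|=U(|x|)$ is a $C^2$ hypersurface. So $\Gamma_a$ generates a closed $C^2$ hypersurface with positive principal curvatures. It satisfies the elliptic equation \eqref{Feq}, and hence is smooth \cite[Lemma 17.16]{GT}.
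\end{proof}

We divide $(1,\infty)$ into the three disjoint sets
\[
\mathcal A=\{a: z_a=1,\ u_*>0\},\qquad \mathcal B=\{a:z_a<1\},\qquad \mathcal S=\{a:z_a=1,\ u_*=0\}.
\]

\begin{lemma}\label{open}
The sets $\mathcal A$ and $\mathcal B$ are open.
\end{lemma}

\begin{proof}
If $a\in\mathcal B$, then $\psi>0$ somewhere just beyond $z_a$. This persists for nearby $a$.

Let $a\in\mathcal A$. By Lemma \ref{end} and \eqref{lower}, the system \eqref{uv}, \eqref{r1} is regular at $(\theta,u,v)=(\pi/2,u_*,v_*)$. Nearby solutions therefore exist up to $\theta=\pi/2$ and end with $u>0$. The function $hr_1\kappa_2\kappa_3-1$ has the sign of $\psi$ for $\theta<\pi/2$, and equals $-1$ at $\theta=\pi/2$. On $\Gamma_a$ it is negative on $(0,\pi/2]$. At $z=0$ it vanishes and has negative $z$-derivative. So it is negative on $(0,\pi/2]$ for nearby solutions as well.
\end{proof}

For Theorem \ref{thm2} we need two known results.

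\begin{lemma}[\cite{S1} for $k=1$, \cite{AMZ} in general]\label{point}
For every smooth closed strictly convex $M_0$, the flow \eqref{flow} has a unique smooth strictly convex solution on a finite maximal interval $[0,T)$, and $M_t$ contracts to a point as $t\to T$.
\end{lemma}

The result of \cite{AMZ} applies because the dual function $(\sigma_n/\sigma_{n-k})^{1/k}$ of $\sigma_k^{1/k}$ is concave and vanishes on the boundary of the positive cone.

\begin{lemma}[\cite{W}]\label{small}
Let $G$ be continuous and nondecreasing in its matrix argument. Suppose that $\varphi=0$ solves $\partial_s\varphi=G(D^2\varphi,D\varphi,\varphi,\cdot\,,s)$ in a parabolic cylinder $Q$, and that $G$ is smooth and uniformly elliptic near the jets of this solution. If $\varphi$ is a solution with $\sup_Q|\varphi|$ sufficiently small, then the parabolic $C^{2,1/2}$ norm of $\varphi$ on the cylinder of half the size is at most $C\sup_Q|\varphi|$.
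\end{lemma}

\section{Behavior near the known solutions}

We first examine $\Gamma_a$ at the two ends of the range $1<a<\infty$. We then study the flow near the cylinder.

\subsection{Behavior of long profile curves}

\begin{proposition}\label{long}
Let $c_0=\big(\binom mk/\binom nk\big)^{1/k}$. If $a^{1+q}>c_0^{-2/(q-1)}$, then $a\in\mathcal B$.
\end{proposition}

\begin{proof}
Suppose that $z_a=1$. By Lemma \ref{exit} and \eqref{rho}, $\eta\le a\rho\le a^{1-q}$ on $[0,1)$. By \eqref{lower},
\[
h^q=F\ge c_0\kappa_2=c_0h/\eta\ge c_0\,h\,a^{q-1}.
\]
Since $q>1$, this gives $h\ge c_0^{1/(q-1)}a$. As $z\to1$, both $\eta$ and $h^2$ tend to $v_*^2$. Hence $c_0^{2/(q-1)}a^2\le a^{1-q}$, contrary to the hypothesis.
\end{proof}

\subsection{Behavior near the round sphere}

The linearization of \eqref{Feq} at the unit sphere is $\Delta w+n(1+q)w=0$. The upper bound in \eqref{range} says that $n(1+q)$ lies below the eigenvalue $2(n+1)$ of the quadratic harmonics, which are the infinitesimal ellipsoids. The next statement is a nonlinear form of this fact.

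\begin{proposition}\label{near}
If $a>1$ is sufficiently close to $1$, then $a\notin\mathcal B$.
\end{proposition}

\begin{proof}
Suppose that $a_i\in\mathcal B$ and $a_i\to1$. We may assume that $z_i=z_{a_i}$ converges to some $z_*\in[0,1]$. We claim that $h,\kappa_1,\kappa_2,\kappa_3$, evaluated on $\Gamma_{a_i}$ at $z_i$, all tend to $1$.

If $z_*<1$, this follows from continuous dependence on $a$. Let $z_*=1$. For fixed $z<1$ and large $i$ we have $v(z_i)\ge v(z)$, and $v(z)\to\sqrt z$. Since $v\le r_2\le h\le a_i$, both $r_2(z_i)$ and $h(z_i)$ tend to $1$. At $z_i$ we have $D=0$, so $\kappa_1/\kappa_3=h\kappa_2\to1$. Also $F=h^q\to1$. The function $t\mapsto F(t,1,t)$ is strictly increasing and equals $1$ at $t=1$. Hence $\kappa_1,\kappa_3\to1$, and the claim follows.

Consequently $\omega(z_i)\to1/n$. But Lemma \ref{exit}(ii) and \eqref{range} give $2\omega(z_i)<q-1<2/n$, a contradiction.
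\end{proof}

\subsection{Behavior of the flow near the cylinder}

In this subsection $\beta\in(0,1)$ is arbitrary, and $\delta=(1-\beta)/2$. We multiply time by a constant so that the speed is
\[
S=\Big(\sigma_k\big/\tbinom mk\Big)^\alpha .
\]
The cylinder $\{|y|=R\}\subset\R^j\times\R^{m+1}$ then has speed $R^{-\beta}$.

Let $\Omega_t$ be the convex bodies bounded by a solution as in Lemma \ref{point}, contracting to the point $p$ at time $T$. Put $R(t)=((1+\beta)(T-t))^{1/(1+\beta)}$. Given an origin and orthonormal axes, the bodies
\[
K_s=\Omega_t/R(t),\qquad s=-\log R(t)+\text{const},
\]
move with outer normal velocity $\langle X,\nu\rangle-S$. We call $K_s$ the \emph{normalized flow}. It exists for all later $s$. The image $p_s=e^sp_0$ of $p$ is an interior point of $K_s$, because the speed $S$ is positive.

We say that the flow is \emph{$\eps$-cylindrical at time $s$} if the origin and axes can be chosen so that $p_s\in\{x=0\}$ and
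\begin{equation}\label{cyl}
\{|y|^2\le1-\eps(1+|x|^2)\}\subset K_s\subset\{|y|^2\le1+\eps(1+|x|^2)\}.
\end{equation}
We treat two cases together:
\begin{enumerate}
\item[(I)] $\beta>m/(m+2)$;
\item[(II)] we admit only flows and coordinates for which $K_s$ is invariant under $O(m+1)$ acting on $y$.
\end{enumerate}

\begin{proposition}\label{improve}
In either case there are $s_0,\eps_0>0$, depending only on $n,k,m,\alpha$, with the following property. If $\eps\le\eps_0$ and a normalized flow is $\eps$-cylindrical at time $0$, then it is $\eps/2$-cylindrical at time $s_0$.
\end{proposition}

The proof needs barriers and a description of the linearized flow. Parts (c) and (d) of the next lemma will exclude the unstable modes that do not come from rigid motions.

\begin{lemma}\label{barrier}
There are $A\ge2$ and $\eps_1>0$, depending only on $n,k,m,\alpha$, such that every normalized flow has the following properties.
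\begin{enumerate}
\item[(a)] If \eqref{cyl} holds at time $0$, and $\eps$ is small in terms of $\bar s$, then for $0\le s\le\bar s$,
\[
K_s\supset\{|y|^2\le1-A\eps e^{2s}-2\eps e^{-\delta s}|x|^2\}.
\]
\item[(b)] If \eqref{cyl} holds at time $0$, then $K_s\subset\{|y|^2\le1+\eps e^{3s}+\eps|x|^2\}$ for $s\ge0$.
\item[(c)] For $0<\eps\le\eps_1$, $K_s$ contains no translate of $\{|y|^2\le1+A\eps-\eps|x|^2\}$.
\item[(d)] If $p_s\in\{x=0\}$, then $K_s$ is not contained in $\{|y|^2\le\mu+\Lambda|x|^2\}$ for any $\mu\in(0,1)$ and $\Lambda>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the ellipsoid $|x|^2/a^2+|y|^2/b^2\le1$ with $a\ge b$. Its support function satisfies $h^2=(1-c^2)b^2+c^2a^2$, where $c$ is the length of the $x$-component of $\nu$. It has $m$ principal curvatures equal to $h/b^2$. The ratio of each remaining one to $h/b^2$ is at most $h^2/a^2\le1$. Hence
\[
hS\le b^{-2\beta}\big(h^{1+\beta}+C_1a^{-2}h^{3+\beta}\big).
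\]
As functions of $h^2$, the power $h^{1+\beta}$ is concave and $h^{3+\beta}$ is convex. Therefore
\[
h^{1+\beta}\le b^{1+\beta}+(1-\delta)b^{\beta-1}a^2c^2,\qquad h^{3+\beta}\le b^{3+\beta}+a^{3+\beta}c^2 .
\]
Since $a^{\beta-1}\to0$ as $a\to\infty$, we obtain, for $b$ close to $1$ and $a$ large,
\begin{equation}\label{ell}
hS\le b^{2\delta}+C_2a^{-2}+\big(1-\tfrac34\delta\big)a^2c^2 .
\end{equation}Fix $A\ge2$ with $\delta A>2C_2$.

(a) Take $b^2=1-A\eps e^{2s}$ and $a^{-2}=2\eps e^{-\delta s}$. For small $\eps$, this ellipsoid lies in the interior of $K_0$ at $s=0$. We have $b^{2\delta}\le1-\delta A\eps$ and
\[
h^2-\tfrac12\partial_s(h^2)=1-c^2+\big(1-\tfrac12\delta\big)a^2c^2 .
\]
So \eqref{ell} gives $\partial_sh<h-S$ on $[0,\bar s]$ when $\eps$ is small. By the comparison principle the ellipsoid stays in $K_s$. It contains the set in (a).

(c) The ellipsoid $E$ in (c) has $b^2=1+A\eps$ and $a^2=b^2/\eps$. Since $\delta<1/2$, we have $\delta A+C_2<A$. For small $\eps$, \eqref{ell} then gives $hS<h^2$. So $S\le\lambda h$ on $\partial E$ for some $\lambda<1$. Suppose that $\Omega_{t_1}$ contains a translate of $R(t_1)E$. By comparison, $\Omega_t$ contains a translate of $\tilde R(t)E$ for $t_1\le t<T$, where
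\[
\tilde R(t)^{1+\beta}=(1+\beta)\big(T-t_1-\lambda(t-t_1)\big).
\]
Since $\tilde R(T)>0$, this contradicts the contraction to a point.

For (b) and (d), let $G=|y|^2-\Lambda|x|^2-\mu(s)$ with $\mu(s)>0$. Suppose that $K_s\subset\{G\le0\}$ touches $\{G=0\}$ at $(x,y)$. Put $N=(|y|^2+\Lambda^2|x|^2)^{1/2}\ge\sqrt\mu$. At this point $\nu=(-\Lambda x,y)/N$ and $\langle X,\nu\rangle=\mu/N$. The second fundamental form of $\partial K_s$ is nonnegative, and it is at least $1/N$ on the $m$ directions tangent to the $y$-sphere. Hence $S\ge N^{-\beta}$. Along the normal motion,
\[
\frac{dG}{ds}=2N\big(\langle X,\nu\rangle-S\big)-\frac{d\mu}{ds}\le2(\mu-\mu^\delta)-\frac{d\mu}{ds}.
\]
So the inclusion $K_s\subset\{G<0\}$ is preserved as long as $d\mu/ds>2(\mu-\mu^\delta)$.

To prove (b), take $\Lambda=\eps$ and $\mu=1+\eps'e^{3s}$ with $\eps'>\eps$, and let $\eps'\to\eps$.

If (d) fails at some time, start there from a slightly larger value of $\mu$, still below $1$, and solve $d\mu/ds=\mu-\mu^\delta<0$. The solution reaches $0$ at a finite time $s_2$, so $K_{s_2}\subset\{|y|^2\le\Lambda|x|^2\}$. This cone has no interior point on $\{x=0\}$. But $p_{s_2}$ is such a point, a contradiction.
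\end{proof}

Write a hypersurface near the cylinder as $y=(1+\varphi(x,\zeta,s))\zeta$, with $\zeta\in S^m$. On the unit cylinder, the derivative of $S$ with respect to a spherical curvature is $\beta/m$. Its derivative with respect to a flat curvature is $d=\beta/(m-k+1)$. So the linearization of the normalized flow at $\varphi=0$ is
\begin{equation}\label{lin}
\partial_sw=d\,\Delta_xw-x\cdot\nabla_xw+\frac\beta m\Delta_\zeta w+(1+\beta)w .
\end{equation}

\begin{lemma}\label{linear}
Let $w$ solve \eqref{lin} on $\R^j\times S^m\times(0,\infty)$, with $|w|\le Ae^{3s}(1+|x|^2)$. Suppose that $\beta>m/(m+2)$, or that $w$ is independent of $\zeta$. Then there are $b_0\in\R$, $b_1\in\R^j$, $b_2\in\R^{m+1}$ and a linear map $B:\R^j\to\R^{m+1}$ such that, for $s\ge2$,
\[
\big|w-b_0e^{(1+\beta)s}-e^{\beta s}b_1\cdot x-\zeta\cdot(e^sb_2+Bx)\big|\le C_3e^{-\gamma s}(1+|x|^2).
\]
The constants $C_3$ and $\gamma\in(0,\delta]$ depend only on $n,k,m,\alpha$. If $w$ is independent of $\zeta$, then $b_2=0$ and $B=0$.
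\end{lemma}

\begin{proof}
Solutions of \eqref{lin} with quadratic growth are unique, by the maximum principle. Hence $w(1+s)=e^{(1+\beta)s}P_sQ_s\,w(1)$. Here $Q_s=\exp(s\beta\Delta_\zeta/m)$, and $P_sf(x)$ is the mean of $f$ under the Gaussian with center $e^{-s}x$ and covariance $d(1-e^{-2s})I$.

Let $|f|\le1+|x|^2$ and $s\ge1$. We claim that
\begin{equation}\label{OU}
P_sf(x)=f_0+e^{-s}f_1\cdot x+O\big(e^{-2s}(1+|x|^2)\big),
\end{equation}
where $f_0\in\R$, $f_1\in\R^j$ and the implied constant are uniformly bounded. For $|e^{-s}x|\le1$, this is Taylor's formula for the Gaussian mean as a function of its center and variance, expanded about $(0,d)$. For $|e^{-s}x|\ge1$, every term in \eqref{OU} is $O(e^{-2s}|x|^2)$.

Split $w(1)$ into its parts of degree $0$, degree $1$, and degree at least $2$ in $\zeta$. On the first two parts $Q_s$ acts by the factors $1$ and $e^{-\beta s}$. By \eqref{OU}, they give the explicit terms of the lemma, with errors $O(e^{(\beta-1)s}(1+|x|^2))$ and $O(e^{-s}(1+|x|^2))$. On the third part, the sup norm of $Q_s$ is $O(e^{-2\beta(m+1)s/m})$ for $s\ge1$. That part therefore contributes $O(e^{(1-\beta(m+2)/m)s}(1+|x|^2))$. It decays if $\beta>m/(m+2)$, and it is absent if $w$ is independent of $\zeta$.
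\end{proof}

\begin{proof}[Proof of Proposition \ref{improve}]
Put $\tau(s)=(C_3+3)e^{-\gamma s}$, and fix $s_0\ge2$ with $\tau(s_0)\le1/2$. Suppose that no $\eps_0$ works for this $s_0$. Then there are $\eps_i\to0$ and normalized flows $K^i_s$ which are $\eps_i$-cylindrical at time $0$, but not $\eps_i/2$-cylindrical at time $s_0$. We use the coordinates in which \eqref{cyl} holds at time $0$.

\smallskip
\emph{Step 1: the linear limit.}
By convexity and Lemma \ref{barrier}(a),(b), over any bounded range of $(x,s)$ and for large $i$, the boundary $\partial K^i_s$ is a smooth radial graph
\[
|y|^2=1+\eps_iw_i(x,\zeta,s),\qquad |w_i|\le Ae^{3s}(1+|x|^2).
\]
Extend $S$ by zero outside the cone $\{\sigma_1>0,\dots,\sigma_k>0\}$. The extension is continuous and monotone. It is smooth and strictly monotone near the curvatures of the cylinder, because $m\ge k$. So Lemma \ref{small} applies, in local coordinates, to the equation for $\varphi=|y|-1$. A subsequence of $w_i$ converges locally in the parabolic $C^2$ norm, on $s>0$, to a solution $w$ of \eqref{lin}. Apply Lemma \ref{linear} to $w$, and put
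\[
g_s(x)=b_0e^{(1+\beta)s}+e^{\beta s}b_1\cdot x .
\]

\smallskip
\emph{Step 2: global inclusions.}
Fix $s\ge2$, and write $\eps=\eps_i$ and $\tau=\tau(s)$. We claim that for large $i$ there is a rigid motion $\Phi_i$ with $\Phi_i(p^i_s)\in\{x=0\}$ and
\begin{equation}\label{incl}
\big\{|y|^2\le1+\eps g_s-\eps\tau(1+|x|^2)\big\}\subset\Phi_iK^i_s\subset\big\{|y|^2\le1+\eps g_s+\eps\tau(1+|x|^2)\big\}.
\end{equation}
In this step, constants may depend on $s$ and $w$, but not on $i$.

Compose the rotation $\exp\frac\eps2\left(\begin{smallmatrix}0&B^T\\-B&0\end{smallmatrix}\right)$ with the translation by $(0,-\frac\eps2e^sb_2)$. Since $|p^i_s|\le2e^s$, a further translation in $x$ of size $O(\eps)$ returns the image of $p^i_s$ to $\{x=0\}$. Let $\Phi_i$ be the resulting map. It satisfies $|\Phi_i(X)-X|\le C\eps(1+|X|)$, and it is the identity in case (II).

We first treat large $|x|$. By Lemma \ref{barrier}, $K^i_s$ contains $\{x=0,\ |y|\le1-C\eps\}$, and $|y|\le1+C\eps$ on $K^i_s\cap\{|x|\le1\}$. Given $(x,y)\in K^i_s$ with $|x|\ge1$ and $y\ne0$, join it to $(0,(1-C\eps)y/|y|)$ and consider the point of the segment over the unit sphere of $\R^j$. This shows that
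\[
|y|\le1+C\eps(1+|x|)\quad\text{on }K^i_s .
\]
A bound of the same form holds on $\Phi_iK^i_s$. It gives the right inclusion in \eqref{incl} over $|x|\ge X_0$, for some $X_0\ge1$ independent of $i$.

Next let $(x,y)$ belong to the left set in \eqref{incl}, with $|x|\ge X_0$. Then $|y|\le C$ and $|x|\le C\eps^{-1/2}$. For large $i$, the point $(\tilde x,\tilde y)=\Phi_i^{-1}(x,y)$ satisfies
\[
|\tilde y|^2\le|y|^2+C\eps(1+|x|),\qquad|\tilde x|^2\le\tfrac54|x|^2 .
\]
Since $\tau\ge3e^{-\delta s}$, this point lies in the set of Lemma \ref{barrier}(a) once $X_0$ is large enough. This gives the left inclusion over $|x|\ge X_0$.

Now fix $X_0$. On bounded sets, $\Phi_i$ changes $x$ by $O(\eps)$, and changes $y$ by $-\frac\eps2(e^sb_2+Bx)+O(\eps^2)$. So every boundary point of $\Phi_iK^i_s$ over $|x|\le X_0$ satisfies
\[
|y|^2=1+\eps\big(w-\zeta\cdot(e^sb_2+Bx)\big)+o(\eps).
\]
The slices of $\Phi_iK^i_s$ over these $x$ are compact convex sets containing $y=0$. Both inclusions over $|x|\le X_0$ now follow from Lemma \ref{linear}. This proves \eqref{incl}.

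\smallskip
\emph{Step 3: $b_0$ and $b_1$ vanish.}
The body $\Phi_iK^i_s$ is the same normalized flow in other coordinates, so Lemma \ref{barrier}(c),(d) apply to it.

Suppose that $b_0<0$. For large $s$ there is $\Lambda>0$ with $g_s+\tau(s)(1+|x|^2)\le-1+\Lambda|x|^2$ for all $x$. For large $i$, the right inclusion in \eqref{incl} then contradicts (d). So $b_0\ge0$.

For $s\ge s_0$ we have
\[
g_s-\tau(s)(1+|x|^2)\ge b_0e^{(1+\beta)s}+\tfrac14e^{2\beta s}|b_1|^2-1-\big|x-\tfrac12e^{\beta s}b_1\big|^2 .
\]
If $(b_0,b_1)\ne0$, the constant term on the right exceeds $A$ for large $s$. For large $i$, the left inclusion in \eqref{incl} then contradicts (c).

Hence $g_s=0$. Taking $s=s_0$ in \eqref{incl} shows that $K^i$ is $\eps_i/2$-cylindrical at time $s_0$ for large $i$. This is the desired contradiction.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
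Let $1\le j\le n-k$, so that $m=n-j$ satisfies $k\le m\le n-1$. By Propositions \ref{long} and \ref{near}, $\mathcal B$ is a nonempty proper subset of $(1,\infty)$. If $\mathcal S$ were empty, Lemma \ref{open} would split $(1,\infty)$ into two disjoint nonempty open sets. Hence there is $a\in\mathcal S$. By Lemma \ref{end}, $\Gamma_a$ generates a smooth closed strictly convex solution of \eqref{Feq}, invariant under $O(j)\times O(n+1-j)$. Let $\Sigma_j$ be the dilate of it which solves \eqref{shr}.

By Lemma \ref{exit}, the support function is strictly decreasing in $\theta\in[0,\pi/2]$. So the points of $\Sigma_j$ farthest from its center of symmetry form a sphere of dimension $j-1<n$. Thus $\Sigma_j$ is not round, and different values of $j$ give hypersurfaces that are not similar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Decrease $\eps_0$ so that Lemma \ref{barrier}(a) holds with $\bar s=s_0$ for all $\eps\le\eps_0$. Suppose that a flow is $\eps_0$-cylindrical at $s=0$, in case (I) or (II). By Proposition \ref{improve}, it is $2^{-i}\eps_0$-cylindrical at time $is_0$ for every $i$. By Lemma \ref{barrier}(a),(b), it is $Ae^{3s_0}2^{-i}\eps_0$-cylindrical for $is_0\le s\le(i+1)s_0$. This proves the convergence to the cylinder.

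By \eqref{cyl}, the diameter of $K_s$ is at least $c\,2^{s/(2s_0)}$. The inradius of $K_s$ is bounded, since an inscribed sphere must disappear no later than $T$. Since $e^{-s}$ is a constant multiple of $(T-t)^{1/(1+\beta)}$, we obtain the stated lower bound for the ratio. It remains to check the initial condition.

(i) Let $E(t)$, $0\le t<T_L$, be the flow of $E_L$. By uniqueness it keeps the symmetries of $E_L$, so it contracts to the origin. Its normalization at $t=0$ is
\[
K_0=\{|y|^2\le b^2-L^{-2}|x|^2\},\qquad b=1/R(0).
\]
Lemma \ref{barrier}(d) gives $b\ge1$. Lemma \ref{barrier}(c), with $\eps=L^{-2}\le\eps_1$, gives $b^2<1+AL^{-2}$. So \eqref{cyl} holds with $\eps=AL^{-2}$. Take $L$ so large that also $2AL^{-2}\le\eps_0$, and use case (II).

(ii) Let $(1-\lambda)E_L\subset\Omega_0\subset(1+\lambda)E_L$ with $\lambda>0$ small. By comparison and scaling,
\[
(1-\lambda)^{1+\beta}T_L\le T\le(1+\lambda)^{1+\beta}T_L .
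\]
For $t=(1-\lambda)^{2+\beta}T_L$ we also have
\[
p\in\Omega_t\subset(1+\lambda)\,E\big((1+\lambda)^{-1-\beta}t\big).
\]
Hence $T\to T_L$ and $p\to0$ as $\lambda\to0$, uniformly in $\Omega_0$. So the convex body $(\Omega_0-p)/R(0)$ tends in the Hausdorff metric to the body $K_0$ of part (i). For small $\lambda$ it satisfies \eqref{cyl} with $\eps=2AL^{-2}$, and case (I) applies.
\end{proof}

\begin{remark}
The threshold $\alpha=1/k$ is visible in \eqref{lin}, where the quadratic Hermite polynomials in $x$ have eigenvalue $k\alpha-1$. For mean curvature flow these modes are neutral, and they govern the ancient ovals studied in \cite{ADS}. For $k\alpha<1$ they decay. When $k=n$ there is no shrinking cylinder and $\omega\equiv1/n$, so neither of our arguments applies. This agrees with \cite{BCD}.
\end{remark}

\begin{remark}
We do not claim that $\Sigma_j$ is unique in its symmetry class. Theorem \ref{thm1} says nothing about closed shrinkers for $k\alpha\le n/(n+2)$, where the sphere is no longer strictly stable. For $\alpha\le1/(k+2)$, Theorem \ref{thm2} gives non-round singularities, but not an open set of them.
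\end{remark}

\end{document}
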